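\documentclass[11pt,reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\ol}{\overline}
\newcommand{\on}{\operatorname}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ee}{\mathbf{e}}
\allowdisplaybreaks

\title{The local law of connected subgraph counts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
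We determine the local law of the number of copies of any fixed connected graph $H$ in $G(n,p)$, for $p$ bounded away from $1$ and down to a polylogarithmic factor above the appearance threshold. For balanced $H$ no such factor is needed. The law is a mixture of Gaussians, indexed by the number of copies of an explicit subgraph of $H$ which we call its core. This extends the theorem of Sah and Sawhney for constant $p$ and that of Cohen Antonir, Hoshen, and Zhukovskii for cliques.

When the core is empty we obtain a local central limit theorem, with no polynomial or logarithmic loss in the range of $p$. When it is nonempty and connected, the local central limit theorem fails. This gives a necessary and sufficient condition for every $H$ which does not contain two disjoint nonadjacent subgraphs with more edges than vertices.

For general $H$ we show that no condition on the order of magnitude of $p$ can be necessary and sufficient. There is a graph on $13$ vertices which, when $n^3p^5=a$ is constant, satisfies the local central limit theorem if and only if $a$ is irrational. We also treat densities close to $1$, where a parity obstruction appears.
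\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
Let $H$ be a fixed connected graph on $h\ge3$ vertices. Let $X_H$ be the number of copies of $H$ in $G(n,p)$, with mean $\mu_H$ and standard deviation $\sigma_H$. Write $m(H)$ for the largest ratio $e(S)/v(S)$ among subgraphs $S$ of $H$, and put
\[\lambda=np^{m(H)}.\]
Ruci\'nski \cite{R88} proved that $X_H$ is asymptotically normal exactly when $\lambda\to\infty$ and $n^2(1-p)\to\infty$. Barbour, Karo\'nski, and Ruci\'nski \cite{BKR} gave a rate of convergence.

These results say nothing about individual values. With $\mc N$ the standard normal density, we say that the \emph{local central limit theorem} holds if
\begin{equation}\label{eq:lclt}
\sup_{x\in\mb Z}\Big|\sigma_H\mb P[X_H=x]-\mc N\Big(\frac{x-\mu_H}{\sigma_H}\Big)\Big|\to0,\qquad
\sum_{x\in\mb Z}\Big|\mb P[X_H=x]-\frac1{\sigma_H}\mc N\Big(\frac{x-\mu_H}{\sigma_H}\Big)\Big|\to0.
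\end{equation}
In Ruci\'nski's range $\sigma_H\to\infty$, so the first statement implies the second. We say that \eqref{eq:lclt} \emph{fails} if even the second is false. Gilmer and Kopparty \cite{GK} proved \eqref{eq:lclt} for triangles and constant $p$. They conjectured it for every connected $H$ throughout Ruci\'nski's range (see also \cite{AM,CHZ}).

For constant $p$, Berkowitz \cite{B1,B2} obtained a polynomial error term and treated cliques, and Fox, Kwan, and Sauermann \cite{FKS} proved nearly optimal anticoncentration for connected $H$. Sah and Sawhney \cite[Theorem~1.1]{SS} then proved \eqref{eq:lclt} for every connected $H$, with both errors $O(n^{\eps-1/2})$. A joint version is due to Sah, Sawhney, and Zhu \cite{SSZ}. For $p\to0$, triangles were handled by R\"ollin and Ross \cite{RR} together with Ara\'ujo and Mattos \cite{AM}. Recently Cohen Antonir, Hoshen, and Zhukovskii \cite{CHZ} proved \eqref{eq:lclt} for all cliques when $\lambda\to\infty$ and $p\le1/2$. For general connected $H$, equidistribution of $X_H$ to a fixed modulus in sparse random graphs is due to DeMarco, Kahn, and Redlich \cite{DKR}.

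We find the local law of $X_H$ for every connected $H$, whether or not it is Gaussian. It can fail to be Gaussian because $X_H$ may be almost a fixed multiple of the number of copies of a subgraph $K$. In that case we show that the remainder is a Gaussian independent of $X_K$, at the level of point probabilities. Mixtures of this kind were found for counts of arithmetic progressions in \cite{BSS,SS}.

\subsection*{Notation}
We write $f\lesssim g$ for $f=O(g)$, $f\asymp g$ for $f=\Theta(g)$, and $f\ll g$ for $f=o(g)$. Constants may depend on $H$, on fixed parameters such as $\eps$, and on $\sup p$ when $p$ is bounded away from $1$. Put $\ee(x)=e^{2\pi ix}$. A subgraph $S\subseteq H$ is a set of edges together with their endpoints, and connected subgraphs are nonempty.

\subsection{Main results}
For $S\subseteq H$ let
\[\Psi_S=n^{v(S)}p^{e(S)},\qquad\Phi_S=\min_{S\subseteq A\subseteq H}\Psi_A.\]

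\begin{definition}
The \emph{levels} $L_1\le\dots\le L_r$ are the numbers $\Phi_F$, as $F$ ranges over the connected subgraphs of $H$. Let $K_i$ be the union of all connected $F\subseteq H$ with $\Psi_F\le L_i$, and let $K_0=\emptyset$.

A sequence $p=p(n)$ is \emph{regular} if the relative order of the $\Psi_S$ is eventually constant and each ratio $L_{i+1}/L_i^2$ has a limit in $[0,\infty]$. An index $1\le i<r$ is a \emph{gap} if this limit is not zero. The \emph{core} is $K_i$ for the largest gap $i$, and is empty if there is no gap.
\end{definition}

Every sequence has a regular subsequence, so regularity costs no generality. When $\lambda>1$ we have $L_1=\min_{S\ne\emptyset}\Psi_S$ and $L_r=\Psi_H$. To avoid a clash of notation we write $K^4$ for the complete graph on four vertices. Our first result is the general local limit theorem.

\begin{theorem}\label{thm:law}
For every connected $H$ there is $C$ such that the following holds. Let $p$ be regular and bounded away from $1$, with $\lambda\to\infty$ and
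\begin{equation}\label{eq:hyp}
\lambda\ge(\log\Psi_H)^C.
\end{equation}
Let $K$ be the core. Put $Y=\mu_HX_K/\mu_K$, with $Y=\mu_H$ if $K=\emptyset$, and
\[\tau^2=\on{Var}[X_H-Y],\qquad g_K(x)=\E\Big[\frac1\tau\mc N\Big(\frac{x-Y}\tau\Big)\Big].\]
Then
\[\sup_{x\in\mb Z}|\mb P[X_H=x]-g_K(x)|=o\Big(\sup_{x\in\mb Z}g_K(x)\Big),\qquad\sum_{x\in\mb Z}|\mb P[X_H=x]-g_K(x)|=o(1).\]
\end{theorem}

\begin{remark}
If $H$ is balanced, that is, $m(H)=e(H)/h$, then $\Psi_H=\lambda^h$ and \eqref{eq:hyp} is automatic. For unbalanced $H$ it is necessary up to the value of $C$. Indeed, if $\lambda^h=o(\log n)$, then Harris's inequality applied to a densest subgraph gives $\mb P[X_H=0]\ge n^{-o(1)}$, whereas $g_K\le1/\tau\lesssim\Psi_H^{-1/2}\le n^{-\Omega(1)}$.
\end{remark}

Our second result says when the law is Gaussian. It does not assume \eqref{eq:hyp}.

\begin{theorem}\label{thm:criterion}
Let $H$ be connected, let $p$ be bounded away from $1$, and let $\lambda\to\infty$.
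\begin{enumerate}[(a)]
\item The local central limit theorem holds if
\begin{equation}\label{eq:nogap}
L_{i+1}\ll L_i^2\qquad\text{for all }1\le i<r.
\end{equation}
If $L_{i+1}\le\lambda^{-\eta}L_i^2$ for all $i$ and a fixed $\eta>0$, then both quantities in \eqref{eq:lclt} are $O(L_1^{\eps-1/2})$ for every $\eps>0$.
\item It fails if $p$ is regular and $K_i$ is connected for some gap $i$. It also fails if \eqref{eq:hyp} is violated for infinitely many $n$.
\item Suppose that $H$ does not contain two vertex-disjoint subgraphs, each with more edges than vertices, with no edge between them. Then \eqref{eq:lclt} holds if and only if \eqref{eq:nogap} does.
\end{enumerate}
\end{theorem}

For constant $p$ the levels have orders $n^2,n^3,\dots,n^h$, so (a) contains \cite[Theorem~1.1]{SS}, with error $O(n^{\eps-1})$. Part (c) applies, for example, to every connected graph on at most eight vertices.

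\begin{corollary}\label{cor:examples}
Let $H$ be connected, let $p$ be bounded away from $1$, and let $\lambda\to\infty$. Then \eqref{eq:lclt} holds if $H$ is vertex-transitive, is edge-transitive, or has at most one cycle. It holds for every $H$ if $L_1\gg np$. If $H$ is $K^4$ with a pendant edge, it holds if and only if $p\gg n^{-3/5}$.
\end{corollary}

In the last example $\lambda\to\infty$ as soon as $p\gg n^{-2/3}$, so the conjecture of Gilmer and Kopparty is false. For $n^{-2/3}(\log n)^{O(1)}\le p\lesssim n^{-3/5}$, Theorem~\ref{thm:law} gives the true law. It is a comb of Gaussians of width $\Theta(\sqrt{n^5p^7})$, centered at the multiples of $4(n-4)p$.

One would like a criterion such as \eqref{eq:nogap} to be necessary and sufficient for every $H$. This is impossible, because with a disconnected core the answer can depend on arithmetic.

\begin{theorem}\label{thm:irrational}
There is a connected graph $H$ on $13$ vertices such that, for fixed $a>0$ and $p=(a/n^3)^{1/5}$, the local central limit theorem holds if $a$ is irrational and fails if $a$ is rational.
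\end{theorem}

Finally we consider the other end of the range.

\begin{theorem}\label{thm:dense}
Let $q=1-p\le1/2$ and $n^2q\to\infty$.
\begin{enumerate}[(a)]
\item If $H$ is connected, $q\gg n^{-1/2}$, and $nq^{m(H)}\ge n^\eta$ for a fixed $\eta>0$, then \eqref{eq:lclt} holds.
\item If $H$ is connected and $q\lesssim n^{-1/2}$, then \eqref{eq:lclt} fails.
\item For every $\beta>0$ there is a connected $H$ such that $X_H$ is even with probability $1-o(1)$ whenever $q\le n^{-\beta}$.
\end{enumerate}
\end{theorem}

Thus $q\gg n^{-1/2}$ is the exact condition when $m(H)<2$, but not in general. Three questions remain open. We give no replacement for \eqref{eq:lclt} where \eqref{eq:hyp} is violated. For a disconnected core, Theorem~\ref{thm:law} reduces \eqref{eq:lclt} to the corresponding statement for $g_K$, but we have no closed form for the answer. For $m(H)\ge2$ there is a range of $q$ between (a) and (b) of Theorem~\ref{thm:dense}.

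\subsection{Overview of methods}
We study $\varphi(T)=\E\,\ee(TX_H/\mu_H)$ for $|T|\le\mu_H/2$. A subgraph at level $L$ moves $X_H/\mu_H$ in steps of order $1/L$, over a range of order $L^{-1/2}$. It should therefore control the frequencies $\sqrt L\lesssim|T|\lesssim L$, and \eqref{eq:nogap} says that these intervals overlap. There are two kinds of ranges.
\begin{enumerate}[1.]
\item For $\lambda^\eps\sqrt L\le|T|\le c_0L$ we show that $\varphi(T)$ is very small. We use Janson's graph factors \cite{J} and the decoupling and Taylor expansion of \cite{B2,SS}. In a sparse graph the subgraphs below level $L$ can survive decoupling and dominate the term we want. We therefore treat their contribution as an arbitrary function of a few rooted counts and expand it in a Fourier series. Each resulting phase has a dominant connected term.
\item Near $|T|=\sqrt{L_{i+1}}$, when $L_{i+1}$ is not much smaller than $L_i^2$, we work in physical space. We prove that $X_H-\mu_HX_{K_i}/\mu_{K_i}$ is nearly Gaussian conditionally on all copies of the components of $K_i$. This produces the mixture in Theorem~\ref{thm:law}, and it is why \eqref{eq:nogap} needs no room to spare.
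\end{enumerate}
The reduction to rooted counts adapts the safe and rigid extensions of Shelah and Spencer \cite{ShS}, together with the standard expression of disconnected counts through connected ones (see \cite{KK,SSZ}). The statistics $\wt\gamma_J$ below play a role similar to that of the integral factor systems of \cite{SSZ}. Exposing a denser graph before the fair coins is related to a device in \cite{CHZ}.

\subsection{Structure of the paper}
Section~\ref{sec:prelim} collects facts on decoupling, graph factors, and levels. Section~\ref{sec:char} bounds characteristic functions. In Section~\ref{sec:llt} we prove Theorems~\ref{thm:law} and~\ref{thm:criterion} and Corollary~\ref{cor:examples}. Section~\ref{sec:dense} treats $p$ close to $1$. Section~\ref{sec:counter} proves Theorem~\ref{thm:irrational} and Theorem~\ref{thm:dense}(c).

\section{Preliminaries}\label{sec:prelim}
In Sections~\ref{sec:prelim}--\ref{sec:llt}, $p$ is bounded away from $1$ and $\lambda$ is sufficiently large. The random graph is $G$, and $x_e$ is the indicator of the pair $e$. Put $d=h^2$.

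For a random variable $Z$ we write $Z\prec a$ if $\|Z\|_t\lesssim t^Ca$ for all $t\ge1$, where $C$ depends only on $H$. This relation respects sums, products, fixed positive powers, and conditional expectations. By Markov's inequality it implies $\mb P[|Z|\ge sa]\lesssim\exp(-s^c)$, with $c>0$ depending only on $H$.

\subsection{Hypercontractivity and decoupling}
We use the following inequality of Bonami.

\begin{theorem}[{\cite[Theorem~9.21]{O}}]\label{thm:bonami}
If $f$ is a polynomial of degree at most $d$ in independent uniform bits, then $\|f\|_t\le t^{d/2}\|f\|_2$ for $t\ge2$.
\end{theorem}

Let $f$ be a real function of independent uniform bits $x_e$, and let $B_1,\dots,B_k$ be disjoint sets of indices, called colors. Take independent copies $x_e'$ of the bits. For $I\subseteq[k]$ let $x^I$ be obtained from $x$ by using $x'_e$ on $\bigcup_{i\in I}B_i$. Put $\alpha f=\sum_I(-1)^{|I|}f(x^I)$. Applying Cauchy--Schwarz once for each color, as in \cite{B2,SS}, gives
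\begin{equation}\label{eq:decouple}
|\E\,\ee(f)|^{2^k}\le\E\,\ee(\alpha f).
\end{equation}
A set of indices is \emph{rainbow} if it meets every color. The operator $\alpha$ kills every function of a set of variables which is not rainbow. Write $y_e=x_e-x_e'$.

\begin{lemma}\label{lem:blocks}
Let $k\le d$, let the sets $B_i^j$ for $i\in[k]$, $j\in[M]$ be disjoint, and let $\mc J_j\subseteq B_1^j\times\dots\times B_k^j$. Suppose that $|\theta|\le1/2$ and $\theta^2|\mc J_j|\gtrsim1$ for all $j$. Put
\[f_j=\theta\sum_{(e_1,\dots,e_k)\in\mc J_j}y_{e_1}\cdots y_{e_k}.\]
If $U$ is a real polynomial of degree at most $d$ in $(x,x')$ with $\|U\|_2\le M^{-d}$, then
\[|\E\,\ee(f_1+\dots+f_M+U)|\lesssim e^{-\Omega(M)}.\]
\end{lemma}

\begin{proof}
We first show that $0\le\E\,\ee(f_j)\le1-c$ for a constant $c>0$. For any color $i$ we have $\E\,\ee(f_j)=\E\prod_{e\in B_i^j}\cos^2(\pi a_e)$, where $a_e$ is the coefficient of $y_e$. So the expectation is nonnegative. Moreover it does not decrease when we delete an index together with the tuples containing it. If $|\mc J_j|\ge2$, some such deletion removes at least one tuple and at most half of them. We may thus assume, keeping $\theta^2|\mc J_j|\gtrsim1$, that either $|\mc J_j|=1$ or $\theta^2|\mc J_j|$ is below any prescribed constant. In the first case the expectation is $1-2^{-k}(1-\cos2\pi\theta)$. In the second, use $\cos z\le1-z^2/2+z^4/24$, the identity $\E f_j^2=2^{-k}\theta^2|\mc J_j|$, and Theorem~\ref{thm:bonami}.

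The squared moduli of the Walsh coefficients of $\ee(\sum f_j)$ form a probability distribution on sets of variables. A set drawn from it meets the $M$ blocks independently, each with probability $1-|\E\,\ee(f_j)|^2\ge c$. By Chernoff's bound, the part of $\ee(\sum f_j)$ of degree at most $cM/2$ has norm $e^{-\Omega(M)}$.

Let $l=\lfloor cM/(2d)\rfloor$ and $P=\sum_{b<l}(2\pi iU)^b/b!$. Theorem~\ref{thm:bonami} gives $\|U^b\|_2\le M^{-db/2}$ for $b\le l$. Hence $\|P\|_2\le2$ and $\|\ee(U)-P\|_2\le e^{-l}$ for large $M$. Since $\deg P\le cM/2$, Cauchy--Schwarz finishes the proof.
\end{proof}

\subsection{Rooted graph factors}
\begin{definition}
A \emph{pattern} is a graph $S$ on at most $h$ vertices. Some of its vertices, the \emph{roots}, are specified elements of $[n]$, and the others are \emph{free}. Every edge must have a free end, and no free vertex may be isolated. We let $v(S)$ count only the free vertices, and put $\Psi_S=n^{v(S)}p^{e(S)}$ and $|S|=v(S)+e(S)\le d$. Isomorphisms fix the roots, and an \emph{embedding} is an injection $\phi\colon V(S)\to[n]$ fixing the roots. Summing over embeddings, define
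\[X_S=\frac1{\on{aut}S}\sum_\phi\prod_{e\in E(S)}x_{\phi(e)},\qquad\gamma_S=\frac1{\on{aut}S}\sum_\phi\prod_{e\in E(S)}(x_{\phi(e)}-p).\]
Put $\mu_S=\E X_S\asymp\Psi_S$, $\ol X_S=X_S/\mu_S$, and $\ol\gamma_S=\gamma_S/\mu_S$.
\end{definition}

A pattern is \emph{connected} if its free vertices induce a nonempty connected graph and no root is isolated. By $A\subseteq S$ we mean a set of edges, with the free vertices it touches and all roots of $S$. Expanding $x_e=p+(x_e-p)$ gives the first of the following relations, and counting vertices gives the second:
\begin{equation}\label{eq:expand}
\ol X_S=\sum_{A\subseteq S}\ol\gamma_A,\qquad\Psi_{A\cup B}\Psi_{A\cap B}\le\Psi_A\Psi_B.
\end{equation}
Subgraphs of $H$ are patterns without roots. For these, $\E\gamma_S^2\asymp\Psi_S$, and the factors of nonisomorphic graphs are orthogonal. In particular $\sigma_H^2\asymp\mu_H^2/L_1$.

For a set $B$ of free vertices let $e_S(B)$ be the number of edges meeting $B$, and put
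\[\Psi_S(B)=n^{|B|}p^{e_S(B)},\qquad\Psi_S^*=\max_B\Psi_S(B)\ge1.\]
For $1\le D\le n$, call $S$ \emph{$D$-safe} if $\Psi_A\ge D$ for all nonempty $A\subseteq S$. In that case $\Psi_S(B)\le\Psi_S/D$ unless $B$ contains all free vertices, and so $\Psi_S^*=\Psi_S$. Any $v$ vertices of $H$ spanning $e$ edges satisfy $n^vp^e\ge\lambda^v$. Hence subgraphs of $H$ are $\lambda$-safe, and $L_1\ge\lambda^2$.

Suppose that $J$ is obtained by gluing $S_2$ onto $S_1$, where all roots of $S_2$, and possibly some of its free vertices, are placed on vertices of $S_1$. Then
\begin{equation}\label{eq:glue}
\Psi_J(B)\le\Psi_{S_1}(B\cap V(S_1))\,\Psi_{S_2}(B\setminus V(S_1)),\qquad\text{so}\qquad\Psi_J^*\le\Psi_{S_1}^*\Psi_{S_2}^*,
\end{equation}
because the two factors count disjoint sets of edges meeting $B$.

\subsection{Moment estimates}
We expand a $t$-th moment as a sum over tuples of $O(t)$ embeddings, grouped by which vertices coincide. There are $t^{O(t)}$ such types. If the union of the images is $U$, the type has at most $n^{v(U)}$ tuples. In all cases below each tuple has expectation at most $e^{O(t)}p^{e(U)}$ in absolute value, apart from its coefficients. It therefore suffices to bound $\Psi_U=n^{v(U)}p^{e(U)}$.

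\begin{lemma}\label{lem:moments}
For every pattern, $X_S\prec\Psi_S^*$ and $\gamma_S\prec\sqrt{\Psi_S^*}$. The first bound remains true if each $x_e$ is replaced by $x_e+p$.
\end{lemma}

\begin{proof}
Consider an ordered list of embeddings of patterns $S_1,S_2,\dots$ with the same roots. Let $B_j$ be the set of free vertices of $S_j$ whose images are used by no earlier embedding. Then $\Psi_U\le\prod_j\Psi_{S_j}(B_j)$, which proves the claims about $X_S$.

Now suppose that every edge of $U$ is covered at least twice. Let $B_j'$ be the set of free vertices of $S_j$ whose images are used by no later embedding. The sets $B_j$ and $B_j'$ are disjoint and no edge of $S_j$ joins them, since otherwise some edge would be covered once. Multiplying the bounds for the list and its reversal gives
\begin{equation}\label{eq:twice}
\Psi_U^2\le\prod_j\Psi_{S_j}(B_j\cup B_j').
\end{equation}
Only such lists contribute to $\E\gamma_S^t$, so the bound on $\gamma_S$ follows by taking $t$ even.
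\end{proof}

Call $R=\sum_{\emptyset\ne S\subseteq H}a_S\ol\gamma_S$ a \emph{normalized statistic} if $\E R^2=1$, $a_S^2\lesssim\Psi_S$ for all $S$, and $a_S^2\lesssim\Psi_S/\lambda$ for disconnected $S$. Lemma~\ref{lem:moments} gives $R\prec1$. Mark one edge in each $S$. Grouping the embeddings by the image of the marked edge gives
\[R=\sum_eu_e(x_e-p),\]
where $u_e$ does not depend on $x_e$. Write $\partial_eR=\partial R/\partial x_e$.

\begin{lemma}\label{lem:derivatives}
Let $R$ be a normalized statistic. Suppose that $\Psi_A\ge\Lambda$ whenever $a_S\ne0$ and $A\subseteq S$ contains the marked edge of $S$. Then for even $k$ with $2\le k\le16$,
\[\sum_e(x_e+p)u_e^k\prec\Lambda^{1-k/2},\qquad p\sum_e(\partial_eR)^k\prec\lambda^{1-k/2},\qquad p(1-p)\sum_eu_e\partial_eR-1\prec\lambda^{-1/6}.\]
\end{lemma}

\begin{proof}
Each embedding of $S$ has coefficient $O(\Psi_S^{-1/2})$. By \eqref{eq:twice}, a type in which every edge is covered at least twice therefore contributes $e^{O(t)}$. We gain a factor $\lambda^{-1/2}$ for each disconnected member of the list. We also gain $\lambda^{-1/2}$ for each member having a vertex which is used both earlier and later. If both ends of its marked edge are used both earlier and later, we may instead gain $\Lambda^{-1/2}$.

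The $t$-th moment of either of the first two sums involves $t$ groups of $k$ embeddings, where the members of a group share an edge. An edge covered once occurs as a single centered factor, so its term vanishes. List the groups one after another. In each group, all members but the first and the last give a gain. This proves the first two bounds.

The sum $p(1-p)\sum_eu_e\partial_eR$ has mean $\E R^2=1$. Its $t$-th central moment, for $t$ even, is a sum of terms $\E\prod_{j\le t}(Z_j-\E Z_j)$, where $Z_j$ comes from a pair of embeddings sharing an edge. The factor $p(1-p)$ accounts for that edge. In a nonzero term every edge is covered at least twice, and every pair shares an edge with another pair.

We claim that each pair has a disconnected member, or has a vertex covered by at least three embeddings. Suppose not. At a vertex common to the two members, each edge of one must be covered by the other. By connectedness the two images coincide. They then meet no other embedding, a contradiction.

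In a uniformly random order, a given embedding containing a triply covered vertex has that vertex used both earlier and later with probability at least $1/3$. So in some order at least $t/3$ of the pairs give a gain, for a total of $\lambda^{-t/6}$.
\end{proof}

\subsection{Levels and cores}
\begin{lemma}\label{lem:core}
Suppose that $1\le i<r$ and $L_{i+1}\ge\lambda^{-1/2}L_i^2$. Then the largest value of $\Psi$ on a component of $K_i$ is $L_i$, and $\min_{S\not\subseteq K_i}\Psi_S=L_{i+1}$.

If $i$ is a gap, then also $L_i\lesssim np$, every component of $K_i$ has more edges than vertices, and $K_i$ is a proper induced subgraph of $H$.
\end{lemma}

\begin{proof}
If $F$ is connected, the minimum defining $\Phi_F$ is attained on a connected graph, since deleting another component decreases $\Psi$. Let $A$ and $B$ be connected, share a vertex, and have $\Psi_A,\Psi_B\le L_i$. Then $\Psi_{A\cup B}\le L_i^2/\lambda<L_{i+1}$. So the level $\Phi_{A\cup B}$ is at most $L_i$, and $A\cup B$ lies in a connected graph with $\Psi\le L_i$. The maximal connected graphs with $\Psi\le L_i$ are therefore vertex-disjoint, and they are the components of $K_i$.

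A connected $F$ thus lies in $K_i$ if and only if $\Phi_F\le L_i$. The first assertions follow, since any $S\not\subseteq K_i$ has a component not contained in $K_i$. In particular $K_i\ne H$.

Let $i$ be a gap and let $A$ be a component of $K_i$. By maximality $A$ is induced, so some edge of $H$ has exactly one end in $A$. Adding it gives $L_i^2\lesssim L_{i+1}\le np\Psi_A\le npL_i$. Hence $\Psi_A\le L_i\lesssim np$. This forces $np\to\infty$ and $p\to0$. It also forces $e(A)>v(A)$, as otherwise $\Psi_A\ge(np)^2$. An edge between two components would give $L_{i+1}\le pL_i^2$, which is impossible at a gap.
\end{proof}

For any $K\subsetneq H$ define $Y$, $\tau$, and $g_K$ as in Theorem~\ref{thm:law}. By \eqref{eq:expand},
\begin{equation}\label{eq:RK}
R_K:=\frac{X_H-Y}\tau=\frac{\mu_H}\tau\sum_{S\not\subseteq K}\ol\gamma_S,\qquad\frac{\mu_H^2}{\tau^2}\asymp\min_{S\not\subseteq K}\Psi_S.
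\end{equation}
This is a normalized statistic, because a disconnected $S\not\subseteq K$ has a component $A\not\subseteq K$ and $\Psi_S\ge\lambda\Psi_A$.

\section{Bounds for graph characteristic functions}\label{sec:char}
\subsection{A conditional central limit theorem}
We use the characteristic function form of Stein's method, due to Tikhomirov \cite{T}. We integrate by parts only in edges which cannot affect the conditioning.

\begin{lemma}\label{lem:clt}
\leavevmode
\begin{enumerate}[(a)]
\item Every normalized statistic satisfies $|\E e^{isR}-e^{-s^2/2}|\lesssim(1+|s|)^3\lambda^{-1/8}$ for all real $s$.
\item Let $K=K_i$, where $i=0$ or $L_{i+1}\ge\lambda^{-1/2}L_i^2$. Let $\mc G$ be the $\sigma$-field generated by the set of all copies in $G$ of components of $K$. There is a $\mc G$-measurable $\Delta\prec\lambda^{-1/8}$ such that, for all real $s$,
\[\big|\E[e^{isR_K}\mid\mc G]-e^{-s^2/2}\big|\le(1+|s|)^3\Delta.\]
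\end{enumerate}
\end{lemma}

\begin{proof}
In (b), put $R=R_K$, and let $\iota_e$ be the indicator that $G+e$ contains a copy of a component of $K$ through $e$. In (a), put $\iota_e=0$ and let $\mc G$ be trivial. Write $w_e=\iota_eu_e$.

If $\mc E$ is an atom of $\mc G$, then $\mathbf 1_{\mc E}(1-\iota_e)u_e$ does not depend on $x_e$. Averaging over $x_e$ and using Taylor's theorem, we get
\[\E\big[\mathbf 1_{\mc E}(u_e-w_e)(x_e-p)e^{isR}\big]=p(1-p)\,\E\Big[\mathbf 1_{\mc E}(u_e-w_e)\big(is\,\partial_eR\,e^{isR}+O(s^2(\partial_eR)^2)\big)\Big].\]
Sum over $e$. The function $\psi(s)=\E[e^{isR}\mid\mc E]$ then satisfies $|\psi'(s)+s\psi(s)|\lesssim(1+s^2)\E[\Delta_0\mid\mc E]$, where
\[\Delta_0=\Big|p(1-p)\sum_eu_e\partial_eR-1\Big|+p\sum_e|u_e|(\partial_eR)^2+p\sum_e|w_e\partial_eR|+\Big|\sum_ew_e(x_e-p)\Big|.\]
Integrating $(e^{s^2/2}\psi)'$ shows that it is enough to prove $\Delta_0\prec\lambda^{-1/8}$. The first two terms are $\prec\lambda^{-1/6}$ by Lemma~\ref{lem:derivatives} and Cauchy--Schwarz. This proves (a) and the case $i=0$.

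Now let $i\ge1$ and $L=L_i$. Since $L\ge\lambda^2$, we have $L_{i+1}\ge L^{7/4}$. List the edges of $H$ as $f_1,f_2,\dots$, with those of $K$ first, and mark the last edge of each $S\not\subseteq K$. By Lemma~\ref{lem:core} we may take $\Lambda=L^{7/4}$ in Lemma~\ref{lem:derivatives}. The sum of $\ol\gamma_S$ over all $S$ with last edge $f_j$ is the average, over embeddings $\phi$ of $H$, of
\[\Big(\frac{x_{\phi(f_j)}}p-1\Big)\prod_{l<j}\frac{x_{\phi(f_l)}}p.\]
So $u_e$ is a polynomial in $x$ with nonnegative coefficients.

Lemmas~\ref{lem:moments} and~\ref{lem:core} give $\sum_e(x_e+p)\iota_e\prec L$. Combining this with the case $k=16$ of Lemma~\ref{lem:derivatives} by H\"older's inequality, we obtain
\begin{equation}\label{eq:w}
\sum_e(x_e+p)w_e\prec L^{15/16}\Lambda^{-7/16}=L^{11/64},\qquad\sum_e(x_e+p)w_e^2\prec(L/\Lambda)^{7/8}=L^{-21/32}.
\end{equation}
By Cauchy--Schwarz, the third term of $\Delta_0$ is $\prec L^{-21/64}$.

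The last term requires cancellation. Let $B$ be an independent random set containing each pair with probability $\rho=L^{-1/4}$, and put $\ol w_e=\E_Bw_e(G\setminus B)$. The function $w_e$ is a nonnegative combination of increasing indicators, each of which is certified by at most $2d$ edges whenever it equals $1$. Hence $(1-2d\rho)w_e\le\ol w_e\le w_e$. By \eqref{eq:w}, replacing $w_e$ by $\ol w_e$ changes the last term by an amount $\prec\rho L^{11/64}=L^{-5/64}$. Since $w_e$ does not depend on $x_e$,
\[\sum_e\ol w_e(x_e-p)=\rho^{-1}\E_B\sum_{e\in B}w_e(G\setminus B)(x_e-p).\]
Given $B$ and $G\setminus B$, the inner summands are independent and centered. Symmetrization and Khintchine's inequality bound the $L^t$ norm of the inner sum by
\[O(\sqrt t)\,\Big\|\Big(\sum_e(x_e+p)w_e^2\Big)^{1/2}\Big\|_t.\]
So $\sum_e\ol w_e(x_e-p)\prec\rho^{-1}L^{-21/64}=L^{-5/64}$. Finally, $L^{-5/64}\le\lambda^{-1/8}$.
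\end{proof}

\subsection{Phases with a dominant graph factor}
We generate $G$ in two rounds. First sample $\Gamma\sim G(n,2\min(p,1-p))$. Then decide each pair of $\Gamma$ by a fair coin. The other pairs are absent if $p\le1/2$ and present otherwise. For a fixed set $W\subseteq[n]$, let $\mc F_W$ be generated by $\Gamma$ and $G[W]$.

Say that $S$ \emph{covers} $J$ if the free vertices of $S$ can be mapped to vertices of $J$, with roots staying fixed, so that every edge of $J$ is the image of an edge of $S$. Then $v(S)\ge v(J)$ and $e(S)\ge e(J)$. If both are equalities, then $S$ and $J$ are isomorphic apart from isolated roots.

\begin{lemma}\label{lem:dominant}
There is $c_1=c_1(H)>0$ such that the following holds for all large $D\le n$. Let $|W|\le n/2$, and let all patterns have their roots in $W$. Let $J$ be connected and $D$-safe, let $|\theta|\le1/2$, and suppose that $s:=\theta^2\Psi_J\ge D$. Let
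\[f=\theta\gamma_J+\xi+\ell,\]
where $\xi$ is a real polynomial of degree at most $d$ with $\xi\prec\sqrt{s/D}$, and $\ell$ is a real linear combination of factors $\gamma_S$ with $S$ not covering $J$. Then
\[\E\big|\E[\ee(f)\mid\mc F_W]\big|\le\exp(-D^{c_1}).\]
\end{lemma}

\begin{proof}
Let $M=\lfloor D^{1/(10d)}\rfloor$. We first choose densities $\rho_a\in(0,1]$ for $a\in E(J)$ such that
\[\Psi'_A:=\Psi_AM^{-v(A)}\prod_{a\in A}\rho_a\ge1\quad\text{for all }A\subseteq J,\qquad\Psi'_J=\theta^{-2}.\]
When all $\rho_a$ equal $1$, the inequalities hold and $\Psi_J'\ge\theta^{-2}$. Lower the $\rho_a$ continuously, one after another, as far as the inequalities allow. At the end every edge lies in some $A$ with $\Psi_A'=1$. Such sets are closed under unions, because $\Psi'_{A\cup B}\Psi'_{A\cap B}\le\Psi'_A\Psi'_B$. So $\Psi_J'=1$ at the end, and we may stop at the moment when $\Psi_J'=\theta^{-2}$. Note that $\prod_a\rho_a=M^{v(J)}/s$.

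For free vertices $u$ of $J$ and $j\in[M]$, take disjoint sets $V_u^j\subseteq[n]\setminus W$ of size $\Theta(n/M)$. For a root $u$ put $V_u^j=\{u\}$. For each edge $a=uv$, sample every pair between $V_u^j$ and $V_v^j$ independently with probability $\rho_a$. Let $B_a^j$ be the set of sampled pairs which lie in $\Gamma$. Let $\mc J_j$ be the set of copies of $J$ with each vertex $u$ in $V_u^j$ and each edge $a$ in $B_a^j$. Over the randomness of both $\Gamma$ and the sample,
\[\E|\mc J_j|\asymp\theta^{-2},\qquad\E|\mc J_j|^2\lesssim\theta^{-4}\sum_{A\subseteq J}\frac1{\Psi_A'}\lesssim\theta^{-4}.\]
By the Paley--Zygmund inequality, block $j$ is \emph{good}, meaning $|\mc J_j|\ge\E|\mc J_j|/2$, with probability $\Omega(1)$. The blocks are independent. Hence $\Omega(M)$ of them are good, except with probability $e^{-\Omega(M)}$.

Also $\E[\xi^2\mid\mc F_W]\prec s/D$. So, outside an $\mc F_W$-event of probability $\exp(-D^{\Omega(1)})$, two things hold. The conditional probability of having $\Omega(M)$ good blocks is at least $2/3$, and $\E[\xi^2\mid\mc F_W]\le sD^{-1/2}$. Fix such an outcome.

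Expand $\xi$ in the Walsh basis of the remaining coins, and use the colors $B_a=\bigcup_jB_a^j$. A given set of at most $d$ pairs is rainbow with probability $O(\prod_a\rho_a)$ over the sample. So, with probability at least $2/3$, the sum of the squares of the rainbow coefficients is $O(M^{v(J)}D^{-1/2})=O(M^{-4d})$. Fix a sample with this property and with $\Omega(M)$ good blocks. Remove the other blocks from the colors, which creates no new rainbow sets. Then $\|\alpha\xi\|_2\lesssim M^{-2d}$.

A rainbow embedding of $S$ shows that $S$ covers $J$, by sending each free vertex with image in some $V_u^j$ to $u$. Hence $\alpha\ell=0$. A rainbow copy of $J$ has exactly one vertex in $\bigcup_jV_u^j$ for each free $u$. Since $J$ is connected, these vertices all belong to the same block. Therefore
\[\alpha\gamma_J=\sum_{j\text{ good}}\ \sum_{E\in\mc J_j}\ \prod_{e\in E}y_e.\]
Now \eqref{eq:decouple} and Lemma~\ref{lem:blocks} bound the conditional expectation by $e^{-\Omega(M)}$.
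\end{proof}

\subsection{Bounds for \texorpdfstring{$\lambda^\eps\sqrt L\le|T|\le c_0L$}{intermediate frequencies}}
Recall that $\varphi(T)=\E\,\ee(T\ol X_H)$. Let $c_0=c_0(H)>0$ be sufficiently small. In particular we require $c_0L_r\le\mu_H/2$.

\begin{proposition}\label{prop:decay}
For every $\eps\in(0,1/2)$ there is $c>0$ such that the following holds if $\log\Psi_H\le\lambda^c$. For every level $L$,
\[|\varphi(T)|\le\exp(-\lambda^{2c})\qquad\text{when }\lambda^\eps\sqrt L\le|T|\le c_0L.\]
The same bound holds for $c_0L_r\le|T|\le\mu_H/2$.
\end{proposition}

The last assertion is Lemma~\ref{lem:dominant} with $W=\emptyset$, $J=H$, $\theta=T/\mu_H$, $\xi=0$, and $D=\lambda$. We prove the main assertion in five steps.

\subsubsection{Separating the lower levels}
Call $A\subseteq H$ \emph{low} if $\Psi_A<L$, or if $A$ is disconnected and $\Psi_A<\lambda L$. We claim that
\begin{equation}\label{eq:split}
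\ol X_H=Z+\sum_{A\text{ low}}b_A\ol X_A,\qquad Z=\sum_{\substack{S\text{ connected}\\\Phi_S\ge L}}\ol\gamma_S+\sum_{\Psi_S\ge\lambda L}b'_S\ol\gamma_S,
\end{equation}
with bounded coefficients $b_A$ and $b_S'$.

Start from $\ol X_H=\sum_S\ol\gamma_S$. Let $A_1,A_2,\dots$ be the maximal subgraphs with $\Psi<L$. By inclusion--exclusion, $\sum_{\Phi_S<L}\ol\gamma_S$ is a signed sum of $\ol X_A$ over intersections $A$ of the $A_j$. These intersections are low. Indeed, if $\Psi_A<L$ and $A\not\subseteq A_j$, then $\Psi_{A\cup A_j}\ge L>\Psi_{A_j}$, and so $\Psi_{A\cap A_j}\le\Psi_A$ by \eqref{eq:expand}.

It remains to absorb the terms $\ol\gamma_S$ with $S=S_1\sqcup S_2$ disconnected and $\Psi_S<\lambda L$. Here $S$, $S_1$, $S_2$, and $\emptyset$ are low, and
\[\ol X_S-\ol X_{S_1}-\ol X_{S_2}+1=\sum_{\emptyset\ne S_1'\subseteq S_1}\ \sum_{\emptyset\ne S_2'\subseteq S_2}\ol\gamma_{S_1'\sqcup S_2'}.\]
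Every graph on the right is disconnected. So \eqref{eq:split} follows by induction on $e(S)$.

\subsubsection{Choosing the roots}
Put $\beta=\eps/d$, and let $\kappa=\kappa(H)>0$ be sufficiently small. By pigeonhole, there is $\delta=\kappa^j\beta/2$ with $0\le j\le(d+1)^2$ such that, writing $\delta'=\kappa\delta$,
\begin{equation}\label{eq:dichotomy}
n^ap^b\notin(\lambda^{\delta'},\lambda^\delta)\qquad\text{for all integers }0\le a,b\le d.
\end{equation}
Below, the constants in exponents $O(\delta')$ depend only on $H$. We take $c$ much smaller than the least possible $\delta'$.

A \emph{$j$-anchor}, for $0\le j\le h$, is a possibly empty subgraph $U\subseteq\Gamma$ on at most $j$ vertices with $\Psi_U^*\le\lambda^{j\delta'}$. Here $U$ is viewed as a pattern without roots. Let $W(\Gamma)$ be the set of all vertices in $h$-anchors. By Lemma~\ref{lem:moments} applied to $\Gamma$, we have $|W(\Gamma)|\le\lambda^{(h+1)\delta'}$ except with probability $\exp(-\lambda^{\Omega(\delta')})$.

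If $\log n\le\lambda^{\delta'}$, let $\mc W$ be the family of all sets of at most this size. Otherwise let $\mc W=\{\emptyset\}$. In the latter case $\lambda=n^{o(1)}$. A nonempty anchor has $\Psi_U<\lambda$, hence $e(U)>m(H)v(U)$, and hence $\Psi_U\le n^{-\Omega(1)}$. So $W(\Gamma)=\emptyset$ except with probability $n^{-\Omega(1)}\le\exp(-\Omega(\lambda^{\delta'}))$. In both cases $|\mc W|\le\exp(\lambda^{O(\delta')})$.

Call a pattern $J$ \emph{basic} if it is connected, $\lambda^\delta$-safe, and has $\Psi_J<L$. For $W\in\mc W$, let $\mc B_W$ be the set of isomorphism types of basic patterns with roots in $W$. Then $|\mc B_W|\le\lambda^{O(\delta')}$. Put $Q=\lceil\Psi_H^2\rceil$. Call $\Gamma$ \emph{typical} if $W(\Gamma)\in\mc W$ and $X_J<Q$ for all $J\in\mc B_{W(\Gamma)}$ and all outcomes of the coins. For $p>1/2$ the last condition always holds. For $p\le1/2$ we have $X_J\le X_J(\Gamma)\prec L$, and we take a union bound over $W$ and $J$. Thus
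\begin{equation}\label{eq:typical}
\mb P[\Gamma\text{ is not typical}]\le\exp(-\lambda^{\Omega(\delta')}).
\end{equation}

\subsubsection{Reduction to basic counts}
Fix a typical $\Gamma$, put $W=W(\Gamma)$, and fix $G[W]$. Call a pattern $S$ \emph{admissible} if $\Psi_S^*<L$ and its roots all lie in a single $(h-v(S))$-anchor.

\begin{lemma}\label{lem:reduce}
If $S$ is admissible, then $X_S$ is a function of the counts $X_J$ of admissible basic patterns $J$ with $|J|\le|S|$.
\end{lemma}

\begin{proof}
We use induction on $|S|$, and then on the number of roots. If $v(S)=0$ or $S$ is basic, there is nothing to prove. Note that turning free vertices into new roots, and deleting the edges between roots, does not increase $\Psi^*$. Three cases remain.

First suppose that $S$ has an isolated root $w$. The embeddings of $S$ in $G$ are those of $S-w$, less those which send some free vertex $u$ to $w$. For each $u$, the latter are counted by the pattern obtained from $S-w$ by turning $u$ into the root $w$, times an indicator determined by $G[W]$. All these patterns are admissible and precede $S$.

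Next suppose that $S$ is not $\lambda^\delta$-safe. Then $p\le1/2$, so $G\subseteq\Gamma$. Choose a minimal nonempty set $B$ of free vertices such that the graph $A$ induced by $B$ and the roots has $n^{|B|}p^{e(A)}<\lambda^\delta$. By minimality $A$ is a pattern and $\Psi_A^*\le\max(1,\Psi_A)$. So $\Psi_A^*\le\lambda^{\delta'}$ by \eqref{eq:dichotomy}. Let $U$ be the anchor containing the roots of $S$. By \eqref{eq:glue}, for every embedding $\phi$ of $A$ in $G$, the graph $U\cup\phi(A)$ is an $(h-v(S)+|B|)$-anchor. All these embeddings therefore lie in $G[W]$ and are known. The extensions of each $\phi$ to $S$ are counted by an admissible pattern with fewer free vertices, obtained by turning $B$ into the roots $\phi(B)$.

Finally suppose that the free vertices split into two nonempty parts with no edge between them. These give patterns $S_1$ and $S_2$ with the same roots as $S$, and $\Psi_S^*=\Psi_{S_1}^*\Psi_{S_2}^*$. Then $X_{S_1}X_{S_2}$ is a positive multiple of $X_S$ plus a combination of counts of \emph{overlaps}, in which some free vertices of $S_1$ are identified with free vertices of $S_2$. By \eqref{eq:glue}, the overlaps are admissible, as are $S_1$ and $S_2$. All of them precede $S$.
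\end{proof}

The conclusion also holds for every low $A\subseteq H$. If $\Psi_A<L$, then $A$ is admissible. Otherwise $A=S_1\sqcup S_2$ with $\Psi_A<\lambda L$, and we use the product formula in the last case. Since $S_1$ and $S_2$ are $\lambda$-safe, both have $\Psi<L$. By the first inequality in \eqref{eq:glue}, each overlap has $\Psi^*\le\Psi_A/\lambda<L$.

\subsubsection{Fourier expansion}
Let $J\in\mc B_W$. In the expansion \eqref{eq:expand} of $\ol X_J$, eliminate the terms with $\Psi_A<\Psi_J$ by subtracting multiples of $\ol X_A$, in decreasing order of $e(A)$. This gives a deterministic identity
\begin{equation}\label{eq:tilde}
X_J=\wt\gamma_J+\sum_{\substack{A\subsetneq J\\\Psi_A<\Psi_J}}c_AX_A,\qquad\wt\gamma_J=\gamma_J+\sum_{\substack{A\subsetneq J\\\Psi_A\ge\Psi_J}}O\Big(\frac{\Psi_J}{\Psi_A}\Big)\gamma_A.
\end{equation}
If $J$ is admissible, then so is each $A$ in the first sum, as $\Psi_A^*=\Psi_A<L$. By Lemma~\ref{lem:reduce}, $X_J-\wt\gamma_J$ is then a function of admissible basic counts $X_{J'}$ with $|J'|<|J|$.

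By \eqref{eq:split} and the previous step, $\ee(T\ol X_H-TZ)$ is a function of the admissible basic counts, bounded by $1$. These counts lie in $\{0,\dots,Q-1\}$. Expand this function in characters modulo $Q$ of the counts with the largest $|J|$. The coefficients are functions of the remaining counts, again bounded by $1$. In each character replace $X_J$ by $\wt\gamma_J$, and absorb the difference into the coefficient. Repeat with the next value of $|J|$. We arrive at
\begin{equation}\label{eq:characters}
\ee(T\ol X_H)=\sum_\theta a_\theta\,\ee(f_{W,\theta}),\qquad f_{W,\theta}=TZ+\sum_{J\in\mc B_W}\theta_J\wt\gamma_J.
\end{equation}
Here each $\theta_J$ ranges over $Q^{-1}\mb Z\cap(-1/2,1/2]$. The $a_\theta$ depend only on $\Gamma$ and $G[W]$, and $|a_\theta|\le1$. The number of vectors $\theta$ is $Q^{|\mc B_W|}\le\exp(\lambda^{O(\delta')})$.

\subsubsection{Finding a dominant term}
Now regard $W\in\mc W$ and $\theta$ as fixed, and drop all conditioning. Define the \emph{size} of a term $a\gamma_S$ to be $a^2\Psi_S$. Every pattern in $f_{W,\theta}$ is $\lambda^\delta$-safe. So by Lemma~\ref{lem:moments}, each term is $\prec$ the square root of its size.

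The \emph{principal} terms are the $\theta_J\gamma_J$ for $J\in\mc B_W$, together with the terms of $TZ$ coming from the first sum defining $Z$, where isomorphic graphs are combined. The latter have coefficients of order $|T|/\Psi_S\le c_0$, hence at most $1/2$ in absolute value. The principal patterns are connected. They are pairwise nonisomorphic, since those of the first kind have $\Psi<L$ and the others have $\Psi\ge L$. As $L$ is a level, some connected $F$ has $\Psi_F=\Phi_F=L$, and its term has size $\Theta(T^2/L)$.

Choose the principal term which maximizes its size times $\lambda^{\beta|J|}$. Call its pattern $J_*$ and its size $s$. Then
\[s\gtrsim\lambda^{-\eps}T^2/L\ge\lambda^\eps.\]
We claim that every other term whose pattern covers $J_*$ has size $O(\lambda^{-\beta}s)$. For a principal term with pattern $J$, this holds because $|J|>|J_*|$. A term of $\theta_J\wt\gamma_J$ with pattern $A\subsetneq J$ has size $O(\theta_J^2\Psi_J)$ by \eqref{eq:tilde}, and $|J|>|A|\ge|J_*|$. The remaining terms of $TZ$ have size $O(T^2/(\lambda L))=O(\lambda^{\eps-1}s)$. This proves the claim.

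There are $\lambda^{O(\delta')}$ terms in all. So the sum $\xi$ of the terms in the claim satisfies $\xi\prec\sqrt{s/\lambda^\delta}$. Lemma~\ref{lem:dominant} with $D=\lambda^\delta$ gives
\[\E\big|\E[\ee(f_{W,\theta})\mid\mc F_W]\big|\le\exp(-\lambda^{c_1\delta}).\]
The event that $\Gamma$ is typical and $W(\Gamma)=W$ lies in $\mc F_W$. Summing over $W$ and $\theta$, and using \eqref{eq:typical} and \eqref{eq:characters}, we obtain
\[|\varphi(T)|\le\exp(-\lambda^{\Omega(\delta')})+\exp\big(\lambda^{O(\delta')}-\lambda^{c_1\delta}\big).\]
This proves Proposition~\ref{prop:decay} when $\kappa$ and then $c$ are small enough.\qed

\section{Local Limit Theorems for Subgraph Counts}\label{sec:llt}
\subsection{The general law}
Assume the hypotheses of Theorem~\ref{thm:law}, with $C$ large. Put $\eps=1/200$, $\mu=\mu_H$, and $\nu(x)=\mb P[X_H=x]$. For functions on $\mb Z$, write $f\approx g$ if $\|f-g\|_1=o(1)$ and $\|f-g\|_\infty=o(\|g\|_\infty)$. This is an equivalence relation, and we must show that $\nu\approx g_K$.

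Fix a smooth even function $\chi$, supported in $[-1,1]$ and equal to $1$ on $[-1/2,1/2]$. Let $\wh\chi(y)=\int\chi(t)\ee(-ty)\,dt$. For $1\le T\le\mu/2$ define
\[\nu_T(x)=\frac1\mu\int\chi\Big(\frac tT\Big)\varphi(t)\,\ee\Big(-\frac{tx}\mu\Big)dt=\E\Big[\frac T\mu\,\wh\chi\Big(\frac{T(x-X_H)}\mu\Big)\Big].\]
Fourier inversion gives the same integral for $\nu$, with the cutoff replaced by the indicator of $[-\mu/2,\mu/2]$.

\begin{lemma}\label{lem:cutoff}
Let $1\le T\le T'\le\mu/2$, and suppose that $|\varphi(t)|\le\mu^{-10}$ for $T/2\le t\le T'$. Then $\nu_T\approx\nu_{T'}$. If $T'=\mu/2$, then also $\nu_T\approx\nu$.
\end{lemma}

\begin{proof}
The differences are uniformly $O(\mu^{-10})$. By Markov's inequality and the rapid decay of $\wh\chi$, each of the functions has $\ell^1$ mass $o(1)$ outside $[-\mu^2,\mu^2]$. Each has sum $1$, and therefore has supremum $\gtrsim\mu^{-2}$.
\end{proof}

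\begin{lemma}\label{lem:cross}
Suppose that $i=0$ or $L_{i+1}\ge\lambda^{-1/2}L_i^2$. If $\sqrt{L_{i+1}}\ll T\lesssim\lambda^{2\eps}\sqrt{L_{i+1}}$, then $\nu_T\approx g_{K_i}$.
\end{lemma}

\begin{proof}
Take $K=K_i$ and $R=R_K$, with $Y$, $\tau$, $\mc G$, and $\Delta$ as before. Note that $Y$ is $\mc G$-measurable. Put $s=T\tau/\mu$. By \eqref{eq:RK} and Lemma~\ref{lem:core}, $1\ll s\lesssim\lambda^{2\eps}$ and $1\le\tau\le\mu$. With $z=(x-Y)/\tau$ and $\wh\chi_s(y)=s\wh\chi(sy)$, we have
\[\nu_T(x)-g_K(x)=\tau^{-1}\E\big[\wh\chi_s(z-R)-\mc N(z)\big].\]
Outside a $\mc G$-event of probability $\exp(-\lambda^{\Omega(1)})\le\mu^{-2}$, we have $\Delta\le\lambda^{-1/10}$ and $\E[(1+|R|)^4\mid\mc G]\le\lambda^\eps$. Off that event, Lemma~\ref{lem:clt}(b) and the bound $|\wh\chi_s(y)|\lesssim s(1+|y|)^{-4}$ give
\[\big|\E[\wh\chi_s(z-R)\mid\mc G]-(\wh\chi_s*\mc N)(z)\big|\lesssim\min\Big(s^4\lambda^{-1/10},\ \frac{s\lambda^\eps}{(1+|z|)^4}\Big).\]
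The geometric mean of these two bounds is $o(1)(1+|z|)^{-2}$, since $11\eps<1/10$. As $s\to\infty$, the function $\wh\chi_s*\mc N-\mc N$ is uniformly $o(1)$ and is $O((1+|z|)^{-4})$, so it too is $o(1)(1+|z|)^{-2}$. Hence
\[|\nu_T(x)-g_K(x)|\le o(1)\,\E\big[\tau^{-1}(1+|z|)^{-2}\big]+\zeta(x),\]
where the contribution $\zeta$ of the exceptional event satisfies $\|\zeta\|_\infty\le\|\zeta\|_1\lesssim\mu^{-2}$.

As a function of $x$, the expectation on the right has bounded $\ell^1$ norm. Its supremum is
\[\lesssim\tau^{-1}\sup_y\mb P[|Y-y|\le\tau]\lesssim\|g_K\|_\infty.\]
Finally $\|g_K\|_\infty\gtrsim1/\mu$, because $0\le Y\le2\mu$ with probability at least $1/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:law}]
Put $T_i^-=2\lambda^\eps\sqrt{L_i}$ and $T_i^+=c_0L_i$, so that $T_i^-\le T_i^+$. Proposition~\ref{prop:decay} and Lemma~\ref{lem:cutoff} give
\begin{equation}\label{eq:within}
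\nu\approx\nu_{T_r^+},\qquad\nu_{T_i^+}\approx\nu_{T_i^-}\quad(1\le i\le r).
\end{equation}
We claim that
\begin{equation}\label{eq:between}
\nu_{T_{i+1}^-}\approx\nu_{T_i^+}\qquad\text{if $1\le i<r$ is not a gap.}
\end{equation}
We may treat two cases on separate subsequences. If $L_{i+1}<\lambda^{-3\eps}L_i^2$, then $T_{i+1}^-\le T_i^+\le T_{i+1}^+$, and Proposition~\ref{prop:decay} and Lemma~\ref{lem:cutoff} apply again. Otherwise $\sqrt{L_{i+1}}\ll T_i^+\lesssim\lambda^{2\eps}\sqrt{L_{i+1}}$, where the first relation holds because $i$ is not a gap. By Lemma~\ref{lem:cross}, both sides of \eqref{eq:between} are then $\approx g_{K_i}$.

Let $i$ be the largest gap, or $0$ if there is none. By \eqref{eq:within} and \eqref{eq:between}, $\nu\approx\nu_{T_{i+1}^-}$. By Lemma~\ref{lem:cross}, $\nu_{T_{i+1}^-}\approx g_{K_i}$.
\end{proof}

\subsection{The Gaussian case}
Suppose that $\theta\to0$ and $\theta\sigma_H\to\infty$. By Poisson summation, the Fourier transform at $\theta$ of the discrete Gaussian in \eqref{eq:lclt} tends to zero. Hence
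\begin{equation}\label{eq:test}
\text{\eqref{eq:lclt} fails if }\ \theta\to0,\quad\theta\sigma_H\to\infty,\quad\text{and}\quad|\E\,\ee(\theta X_H)|\gtrsim1.
\end{equation}

\begin{lemma}\label{lem:obstruction}
Let $\lambda\to\infty$ and $\emptyset\ne K\subsetneq H$. If $\Psi_S\gtrsim\Psi_K^2$ for all $S\not\subseteq K$, then \eqref{eq:lclt} fails.
\end{lemma}

\begin{proof}
Take $\theta=\mu_K/\mu_H$. Then $\theta\lesssim1/\Psi_K\to0$ and $\theta\sigma_H\gtrsim\sqrt{\Psi_K}\to\infty$. By \eqref{eq:RK}, $\theta X_H=X_K+\theta\tau R_K$ with $\theta\tau=O(1)$. Since $X_K$ is an integer, Lemma~\ref{lem:clt}(a) gives $|\E\,\ee(\theta X_H)|\gtrsim1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
(a) We may pass to a regular subsequence. A densest subgraph shows that $L_1\le\lambda^h$, and \eqref{eq:nogap} gives $\Psi_H\le L_1^{2^r}$. So \eqref{eq:hyp} holds, and Theorem~\ref{thm:law} applies with $K=\emptyset$.

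Under the stronger hypothesis take any $\eps<\min(\eta/3,1/2)$. The intervals in Proposition~\ref{prop:decay} then cover $[\lambda^\eps\sqrt{L_1},\mu_H/2]$. The theorem of Barbour, Karo\'nski, and Ruci\'nski \cite{BKR} states that $(X_H-\mu_H)/\sigma_H$ is within $O(L_1^{-1/2})$ of a standard normal in the bounded Lipschitz metric. So their characteristic functions at $s$ differ by $O((1+|s|)L_1^{-1/2})$. Using this for $|s|\lesssim\lambda^\eps$, Fourier inversion bounds the first quantity in \eqref{eq:lclt} by $O(\lambda^{2\eps}L_1^{-1/2})$. Sum this estimate over $|x-\mu_H|\le\lambda^\eps\sigma_H$, and use $X_H-\mu_H\prec\sigma_H$ for the tail. The second quantity is then $O(\lambda^{3\eps}L_1^{-1/2})$. This suffices, as $\eps$ is arbitrary.

(b) If $i$ is a gap and $K_i$ is connected, then Lemma~\ref{lem:core} shows that Lemma~\ref{lem:obstruction} applies to $K_i$. Along a subsequence violating \eqref{eq:hyp}, $H$ is unbalanced and $\lambda=n^{o(1)}$. Let $K$ be the union of the subgraphs with $e(S)=m(H)v(S)$. The function $m(H)v(S)-e(S)$ is nonnegative and submodular, so it vanishes on $K$. Thus $K\ne H$ and $\Psi_K=\lambda^{v(K)}=n^{o(1)}$. Every $S\not\subseteq K$ has $\Psi_S\ge n^{\Omega(1)}$, so Lemma~\ref{lem:obstruction} applies again.

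(c) If \eqref{eq:nogap} is false, some regular subsequence has a gap $i$. By Lemma~\ref{lem:core} and the hypothesis on $H$, the graph $K_i$ is connected. Now use (b).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
At a gap, $K_i$ is a nonempty proper induced subgraph which is invariant under the automorphisms of $H$. So $H$ is neither vertex-transitive nor edge-transitive. By Lemma~\ref{lem:core}, $H$ also has more than one cycle, and $L_1\lesssim np$. This proves the first two assertions.

Let $H$ be $K^4$ with a pendant edge. If $p\gg n^{-3/5}$, then $L_1\gg np$. If $n^{-2/3}\ll p\lesssim n^{-3/5}$, then every $S$ containing the pendant edge has $\Psi_S\ge n^5p^7\gtrsim(n^4p^6)^2$. So Lemma~\ref{lem:obstruction} applies with $K=K^4$.
\end{proof}

\section{Densities Close to One}\label{sec:dense}
In this section $\gamma_S$, $\Psi_S$, and $\lambda$ refer to the complement of $G$, which is distributed as $G(n,q)$. The symbols $X_H$, $\mu_H$, $\sigma_H$, and $\varphi$ keep their meaning. Complementation only changes the signs of graph factors. So \eqref{eq:expand} gives
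\[TX_H/\mu_H=T+\sum_S\theta_S\gamma_S,\qquad|\theta_S|\asymp|T|n^{-v(S)},\]
summed over the isomorphism types of nonempty subgraphs of $H$. The term of $S$ has size
\[s_S=\theta_S^2\Psi_S\asymp T^2q^{e(S)}n^{-v(S)}.\]
The coefficient of the single edge is $-T/P$, where $P=p\binom n2/e(H)$. Among the other terms the path with two edges has the largest size up to constants, namely $\Theta(T^2q^2/n^3)$. Disconnected terms are smaller than this by a factor $\gtrsim n$. Put $T_0=\mu_H/\sigma_H\asymp n/\sqrt q$.

\begin{proof}[Proof of Theorem~\ref{thm:dense}(a)]
Put $\eps=\eta/100$ and $\beta=\eps/d$. We use Lemma~\ref{lem:dominant} with $W=\emptyset$ and $D=n^\beta$. All subgraphs of $H$ are $D$-safe.

Let $3\le k\le h$, and suppose that $n^{\eps+k/2}q^{-(k-1)/2}\le|T|\le c_0n^k$. A $k$-vertex subtree of $H$ then has size $\gtrsim n^{2\eps}$. Among the connected $k$-vertex subgraphs, choose $J$ maximizing $s_Jn^{\beta e(J)}$. Then $s_J\gtrsim n^\eps$ and $|\theta_J|\le1/2$. Let $S$ be another type which covers $J$. If $v(S)=k$, then $S$ is connected and has more edges, so $s_S\le n^{-\beta}s_J$. If $v(S)>k$, then $s_S\lesssim s_J/n$. Lemma~\ref{lem:dominant} gives $|\varphi(T)|\le\exp(-n^{\Omega(1)})$. For $c_0n^h\le|T|\le\mu_H/2$ it gives the same bound with $J=H$. Since $q\ge n^{-1/2}$, these ranges cover $n^{\eps+3/2}/q\le|T|\le\mu_H/2$.

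For smaller $|T|$, write $T=jP+t$ with $j\in\mb Z$ and $|t|\le P/2$, so that $|j|\lesssim n^\eps$. The edge factor differs from an integer by a constant. We may therefore replace its coefficient by $-t/P$, which does not change $|\varphi(T)|$. Its size becomes $\Theta(t^2/T_0^2)$, while the other terms have size $O(n^{2\eps})$. If $|t|\ge n^{3\eps/2}T_0$, then Lemma~\ref{lem:dominant} applies with $J$ a single edge. Otherwise Lemma~\ref{lem:clt}(a) gives, up to a factor of modulus one,
\[\varphi(T)=e^{-2\pi^2V}+O(n^{9\eps/2-\eta/8}),\qquad V\asymp t^2/T_0^2+T^2q^2/n^3,\]
where $V$ is the variance of the modified sum.

These $T$ form a set of measure $O(n^{5\eps/2}T_0)$, so the error terms integrate to $o(T_0)$. For $j=0$ the factor is $\ee(T)$ and $V=T^2/T_0^2$. The main terms with $j\ne0$ integrate to
\[O(T_0)\sum_{j\ne0}e^{-\Omega(j^2nq^2)}=o(T_0).\]
Hence $\int_{|T|\le\mu_H/2}|\varphi(T)-\ee(T)e^{-2\pi^2T^2/T_0^2}|\,dT=o(T_0)$, and Fourier inversion gives \eqref{eq:lclt}.
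\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}(b)]
Take $T=P$. The edge term is constant modulo $1$, and the other terms have total variance $\Theta(nq^2)=O(1)$. Passing to a subsequence, either this variance tends to zero or $q\asymp n^{-1/2}$. In the second case all terms but the two-edge path are $o(1)$ in $L^2$. That term is asymptotically normal, by Lemma~\ref{lem:clt}(a) with the path in place of $H$. In both cases $|\varphi(P)|\gtrsim1$. Since $P/\mu_H\to0$ and $P/T_0\asymp n\sqrt q\to\infty$, we conclude by \eqref{eq:test}.
\end{proof}

\section{Counterexamples}\label{sec:counter}
\subsection{Dependence on irrationality}
Let $A=K^4$. Let $B$ consist of five triangles sharing one edge, so that $B$ has $7$ vertices, $11$ edges, and $240$ automorphisms. Form $H$ by joining a vertex of $A$ to a vertex of $B$ by a path with three edges. Then $H$ has $13$ vertices and $20$ edges.

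\begin{proof}[Proof of Theorem~\ref{thm:irrational}]
We have $\Psi_S\asymp n^{w(S)/5}$, where $w=5v-3e$. Here $w(A)=w(B)=2$ and $w(H)=5$. Every proper subgraph of $A$ with at least one vertex has $w\ge5$. Every such subgraph of $B$ has $w\ge3$, since any $v\ge2$ vertices of $B$ span at most $2v-3$ edges. A pendant edge adds $2$ to $w$, and the whole joining path adds $1$. So every $S$ contained in neither $A$ nor $B$ has $w(S)\ge4$, with equality for $A$ plus a pendant edge.

It follows that $\lambda\ge n^{\Omega(1)}$ and that there is exactly one gap $i$. It satisfies
\[L:=L_i\asymp n^{2/5},\qquad L_{i+1}\asymp L^2,\qquad K:=K_i=A\sqcup B.\]
Moreover $\mu_B/\mu_A=a/10+O(1/n)$.

Suppose first that $a$ is irrational. Fix $\omega$ and let $c_0L/2\le T\le\omega L$. By \eqref{eq:expand} and Lemma~\ref{lem:moments},
\[T\ol X_H\equiv\theta_AX_A+\theta_BX_B-T+\xi\pmod1,\qquad\xi\prec1,\]
where $\theta_A,\theta_B\in[-1/2,1/2]$ are congruent to $T/\mu_A$ and $T/\mu_B$. These two quotients lie in a compact subset of $(0,\infty)$, and their ratio tends to an irrational number. Hence $\max(|\theta_A|,|\theta_B|)\gtrsim_\omega1$ for large $n$.

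Apply Lemma~\ref{lem:dominant} with $W=\emptyset$ and $D=n^{1/20}$. If $|\theta_B|\ge n^{-1/20}$, take $J=B$. Then $s\gtrsim n^{3/10}$, and no other graph factor in $X_A$ or $X_B$ covers $B$. Otherwise take $J=A$, so that $s\asymp L$, and include $\theta_B(X_B-\mu_B)\prec n^{-1/20}\sqrt L$ in $\xi$. In both cases $|\varphi(T)|\le\mu_H^{-10}$ for large $n$.

By a diagonal argument this remains true for some $\omega=\omega(n)\to\infty$, which we may take to be at most $\log n$. Theorem~\ref{thm:law}, Lemma~\ref{lem:cross}, and Lemma~\ref{lem:cutoff} now give
\[\nu\approx g_K\approx\nu_{\omega L}\approx\nu_{T_i^+}.\]
There is no gap below $i$. So \eqref{eq:within}, \eqref{eq:between}, and Lemma~\ref{lem:cross} give $\nu_{T_i^+}\approx g_\emptyset$. This is \eqref{eq:lclt}.

Now suppose that $a$ is rational. Choose a positive integer $j$ with $ja/10\in\mb Z$, and put $T=j\mu_B$. Then $T/\mu_B$ is an integer, and $T/\mu_A$ is within $O(1/n)$ of an integer. Since $B$ contains no $K^4$, a copy of $A$ and a copy of $B$ can meet only in a proper subgraph of $A$. Such a subgraph has $w\ge5$. Counting overlaps therefore gives $\E|\ol X_K-\ol X_A\ol X_B|\lesssim1/n$. Thus, modulo $1$ and up to an error tending to zero in probability,
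\[T\ol X_H\equiv-T+T(\ol X_A-1)(\ol X_B-1)+\frac{T\tau}{\mu_H}R_K.\]
Up to $o(L^{-1/2})$ in $L^2$, the two factors in the product equal $\ol\gamma_A$ and $\ol\gamma_B$. After scaling, these converge to independent normals, by Lemma~\ref{lem:clt}(a) and the Cram\'er--Wold device. By Lemma~\ref{lem:clt}(b), $R_K$ is asymptotically normal and independent of $(X_A,X_B)$.

Along a subsequence, the last two terms therefore converge in distribution to $b_1Z_1Z_2+b_2Z_3$, where $b_1,b_2$ are finite and the $Z_l$ are independent standard normals. Hence
\[|\varphi(T)|\to(1+4\pi^2b_1^2)^{-1/2}e^{-2\pi^2b_2^2}>0.\]
Since $T/\mu_H\to0$ and $T\sigma_H/\mu_H\asymp\sqrt L\to\infty$, we conclude by \eqref{eq:test}.
\end{proof}

\subsection{A parity obstruction}
\begin{proof}[Proof of Theorem~\ref{thm:dense}(c)]
Let $C_1,\dots,C_N$ be all connected graphs on $t$ vertices, up to isomorphism. Since $N\ge2^{\binom t2-1}/t!$, we can fix $t$ with $N>t^{2t/\beta}$. Let $H$ be the complement of $C_1\sqcup\dots\sqcup C_N$. It is connected, since its complement is not.

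A copy of $H$ in $G$ determines an unordered family of disjoint $t$-sets $U_1,\dots,U_N$ which are completely joined to one another in $G$. Fix such a family. Let $M_{ij}$ be the number of spanning subgraphs of $G[U_j]$ isomorphic to the complement of $C_i$. The number of copies of $H$ which give this family is the permanent of $(M_{ij})$.

If $q\le n^{-\beta}$, a union bound shows that with probability $1-o(1)$ every $t$-set spans at most $t/\beta$ nonedges of $G$. On this event there are at most $t^{2t/\beta}<N$ possible isomorphism types for $G[U_j]$. So two columns of $(M_{ij})$ are equal, and its permanent is even. Summing over all families shows that $X_H$ is even.
\end{proof}

\end{document}
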